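\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{cor}{Corollary}[section]

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
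\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}

\title[Nearly-parallel $G_2$-manifolds with non-torsion $p_1$]{Nearly-Parallel $G_2$-Manifolds with Non-Torsion First Pontryagin Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct closed simply connected nearly-parallel $G_2$-manifolds whose first Pontryagin class has infinite order. They occur in infinitely many homotopy types, and none of them is homeomorphic to a Sasaki--Einstein manifold. The construction rests on a general gluing theorem, which inserts a family of Taub--NUT spaces along a nondegenerate Lagrangian submanifold of a circle quotient.

As an application, we find a manifold on which one homotopy class of $G_2$-structures meets infinitely many components of the moduli space of nearly-parallel structures.
\end{abstract}

\maketitle

\section{Introduction and main results}
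\label{intro}

A $G_2$-structure $\varphi$ on a $7$-manifold is \emph{nearly-parallel} if, after scaling, $d\varphi=4\,{*}\varphi$. We always use this normalisation. Such a structure is the same as a metric with a real Killing spinor, and the metric is Einstein with positive constant. A closed simply connected example is either Sasaki--Einstein or \emph{proper}, which means that its Killing spinor is unique up to scale \cite{FKMS97}.

LeBrun \cite[Proposition 2.2]{LeB25} proved that $p_1$ is a torsion class on every closed Sasaki--Einstein $7$-manifold. He deduced that such a manifold never carries a metric with holonomy $G_2$. Aleshin \cite[Section 7]{Ale26} observed that $p_1$ is also torsion for all proper examples known at the time. The new inhomogeneous proper structure of Salamon and Singhal on the Berger space \cite{SS26} follows the same pattern. This property is the basis of Aleshin's study of nearly-parallel structures through the Crowley--Nordstr\"om invariants $\nu$ and $\xi$. When $p_1$ is torsion, there are infinitely many \emph{deformation classes} of $G_2$-structures (homotopy classes modulo spin diffeomorphisms), and $\xi$ distinguishes all of them \cite{CN15}.

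This raises the question of whether a Killing spinor forces $p_1$ to be torsion in dimension seven. We show that it does not.

\begin{thm}
\label{thm:main}
For $n=1$ and for every $n\geqslant 3$ there is a closed simply connected $7$-manifold $M$ with a proper nearly-parallel $G_2$-structure such that
\[
H^4(M,\Z)\cong\Z^n\qquad\text{and}\qquad p_1(M)\neq0 .
\]
\end{thm}

To our knowledge these are the first examples with $p_1\neq0$ rationally. Novikov's theorem on the topological invariance of rational Pontryagin classes gives the following.

\begin{cor}
There are infinitely many homotopy types of closed simply connected nearly-parallel $G_2$-manifolds which are homeomorphic neither to a Sasaki--Einstein manifold nor to a homogeneous nearly-parallel $G_2$-manifold.
\end{cor}

On these manifolds the homotopy theory of $G_2$-structures behaves quite differently from the case of Aloff--Wallach spaces.

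\begin{thm}
\label{thm:homotopy}
There is a closed simply connected $7$-manifold $M$ with the integral cohomology ring of $S^3\times(\CP^2\#\,2\overline{\CP}{}^2)$, and with $p_1(M)$ equal to four times a generator of $H^4(M,\Z)$, such that:
\begin{enumerate}
\item $M$ has only finitely many deformation classes of $G_2$-structures;
\item one homotopy class of $G_2$-structures on $M$ contains a sequence of proper nearly-parallel structures whose volumes tend to zero.
\end{enumerate}
\end{thm}

The volume is locally constant on the space of Einstein metrics with a fixed nonzero Einstein constant \cite[Corollary 12.52]{Bes87}. So the moduli space of nearly-parallel structures on $M$ has infinitely many components which no homotopy invariant can tell apart.

Both results follow from a general existence theorem. Its terms are defined in Section \ref{sect:lagr}.

\begin{thm}[Gluing along a Lagrangian submanifold]
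\label{thm:glue}
Let $(M,\varphi_0)$ be a closed nearly-parallel $G_2$-manifold with a free circle action which preserves $\varphi_0$, has orbits of constant length, and has simply connected quotient $Z$. Let $L\subset Z$ be a closed embedded Lagrangian submanifold, possibly disconnected. Let $\cP$ be a circle bundle over $Z\setminus L$ which has degree one on the spheres linking $L$. Suppose that these data are nondegenerate with respect to a compact symmetry group.

Then for every large $k$ the closed manifold
\[
M_k=\bigl((M/\Z_k)\otimes\cP\bigr)\cup L
\]
carries a nearly-parallel $G_2$-structure, and $k\Vol(M_k)\to\Vol(M)$ as $k\to\infty$.
\end{thm}

The surgery $M\mapsto M_k$, with the Taub--NUT space as transverse model, is the ``circle surgery'' of Zhou \cite{Zho26}, which is the closest earlier work. Zhou gives a complete existence proof for nearly K\"ahler structures on $S^2\times S^4$, where the surgery is performed along two orbits of the symmetry group. He also describes seven-dimensional versions, including surgeries on the squashed sphere which would have $b_3>0$, but omits the analysis for them. In Theorem \ref{thm:glue} the components of $L$ need not be orbits, so the obstruction to gluing is a field on $L$ and not a finite set of numbers. Our examples need this generality.

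In physics the surgery corresponds to adding a D6-brane, as in \cite{GJ09}. Related torsion-free constructions are those of Joyce and Karigiannis \cite{JK21}, who glue Eguchi--Hanson spaces along a $3$-manifold, and of Foscolo, Haskins and Nordstr\"om \cite{FHN21}, who use collapsing circle bundles.

We apply Theorem \ref{thm:glue} to the Hopf fibration $S^7\to\CP^3$, with $L$ a union of copies of $S^2\times S^1$ and $S^3$. The Pontryagin class comes from linking. Two $2$-spheres in $L$ bound a $3$-manifold which meets a third component of $L$ once, and $p_1$ takes the value $\pm4$ on the preimage of this $3$-manifold.

\begin{remark}
Theorem \ref{thm:main} shows that LeBrun's argument does not extend from Sasaki--Einstein metrics to nearly-parallel structures. We do not decide whether one closed manifold can carry both a nearly-parallel structure and a metric with holonomy $G_2$.
\end{remark}

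Section \ref{sect2} contains the general facts on $G_2$-structures that we need. In Section \ref{sect3} we solve the equation on $M_k$ up to an arbitrary power of $1/k$, and in Section \ref{sect4} we pass to an exact solution. Section \ref{sect5} constructs the Lagrangian submanifolds of $\CP^3$. Section \ref{sect6} computes $p_1$ and proves Theorems \ref{thm:main} and \ref{thm:homotopy}. The analysis on the Taub--NUT space is done in Appendix \ref{appx}.

\section{\texorpdfstring{Nearly-parallel $G_2$-structures}{Nearly-parallel G2-structures}}
\label{sect2}

\subsection{The linearised equation}

Let $\varphi$ be any $G_2$-structure on a closed manifold, and write $\psi=\Theta(\varphi)=*\varphi$. We use the type decomposition of forms and the standard identities of \cite{Bry06}. The derivative of $\Theta$ is $*J$, where $J=\frac43\pi_1+\pi_7-\pi_{27}$. Put
\[
E(\varphi)=d\varphi-4\psi,\qquad \cT(\varphi)=(E,dE)=(d\varphi-4\psi,\,-4d\psi).
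\]
Both components of $\cT$ are of first order in $\varphi$. A bound on $\cT$ gives a bound on $\nabla\varphi$. The linearisation of $E$ and the action of vector fields are
\[
\cL b=db-4\,{*}Jb,\qquad \delta Y=L_Y\varphi .
\]
By naturality, $\cL\delta Y=L_YE$. Since $\int\varphi\wedge d\varphi$ and the volume are diffeomorphism invariant, $\int E\wedge L_Y\varphi=0$ for all $Y$. This is the Bianchi identity
\begin{equation}
\label{eq:bianchi}
\delta^*{*}E=0,\qquad\text{that is,}\qquad dE\wedge\iota_Y\varphi=E\wedge\iota_Yd\varphi\quad\text{for all }Y .
\end{equation}
Norms without a subscript are $L^2$ norms.

\begin{lemma}
\label{lem:energy}
With $C$ depending only on $\sup|\cT(\varphi)|$, all vector fields $Y$ and $3$-forms $b$ satisfy
\begin{align*}
\|\nabla Y\|&\leqslant C(\|\delta Y\|+\|Y\|),\\
\|d^*b\|&\leqslant C(\|db\|+\|d{*}Jb\|+\|\delta^*b\|+\|b\|).
\end{align*}
\end{lemma}
\begin{proof}
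For a $1$-form $\alpha$ we have
\[
2\|\pi_7d\alpha\|^2-\|\pi_{14}d\alpha\|^2=\int d\alpha\wedge d\alpha\wedge\varphi=\int\alpha\wedge d\alpha\wedge d\varphi .
\]
Hence $\|d\alpha\|\leqslant C(\|\pi_7d\alpha\|+\|\alpha\|)$. Up to terms of size $|Y|$, the form $\delta Y$ determines $\pi_7dY^\flat$ and the symmetric part of $\nabla Y$. This gives the first estimate.

For the second, write $*(J+1)b=f\psi+\alpha\wedge\varphi$. Then
\[
d{*}b=-d{*}Jb+df\wedge\psi+d\alpha\wedge\varphi+O(|b|).
\]
Up to $O(|b|)$, the field $\delta^*b$ determines $\pi_7d{*}b$. So the right side of the estimate controls $\|df\wedge\psi+\pi_7d\alpha\wedge\varphi\|$. The inner product of these two summands is a fixed multiple of $\int df\wedge d\alpha\wedge\psi$, and by Stokes' theorem it is at most $C\|df\|\|\alpha\|$. We therefore control $df$ and $\pi_7d\alpha$ separately, then $d\alpha$, and then $d{*}b$.
\end{proof}

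Applied in flat space, the lemma shows that the operator
\begin{equation}
\label{eq:system}
b\longmapsto(\cL b,\ d{*}Jb,\ \delta^*b)
\end{equation}
has injective symbol, and so does $\delta$. Let $Q=\delta(\delta^*\delta)^{-1}\delta^*$ be the orthogonal projection onto the image of $\delta$. It is pseudodifferential of order zero. Consider the formally self-adjoint operator on $3$-forms
\[
\cA=*\cL+Q=*d-4J+Q .
\]

\begin{lemma}
\label{lem:fredholm}
Let $G$ be a compact group preserving $\varphi$. If $\cA$ is injective on smooth $G$-invariant forms, then it is invertible on $G$-invariant forms, and the inverse is given by a pseudodifferential operator of order zero.
\end{lemma}
\begin{proof}
Let $\Pi$ be the projection onto closed forms. Since $\Pi\,{*}d=0$, the operator $\bigl(\Pi+(1+\Delta)^{-1/2}(1-\Pi)\bigr)\cA$ has order zero. Its symbol at $\xi\neq0$ is triangular with respect to $\xi\wedge\Lambda^2$ and its orthogonal complement. The block on the complement comes from $*d$ and is invertible.

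The other block is the symbol of $Q-4\Pi J\Pi$. The symbol of $Q$ projects onto the forms $\xi\wedge\iota_Y\varphi$. These are killed by the symbol of $\Pi J\Pi$, because $*J(\xi\wedge\iota_Y\varphi)=\xi\wedge\iota_Y\psi$. So an element of the kernel of this block is killed by both symbols. It then lies in the kernel of the symbol of \eqref{eq:system}, and vanishes.

Thus $\cA$ has a left parametrix of order zero, whose adjoint is a right parametrix. The claim follows from the Fredholm alternative.
\end{proof}

\subsection{Circle actions and Lagrangian submanifolds}
\label{sect:lagr}

Let $(M,\varphi_0)$ and $Z$ be as in Theorem \ref{thm:glue}. A subscript $0$ on an operator refers to $\varphi_0$. Let $K$ be the unit generator of the circle action, $2\pi\ell$ its period, and $\theta_0=K^\flat$. The forms $\omega=\iota_K\varphi_0$ and $\sigma=\iota_K\psi_0$ descend to $Z$ and define an $SU(3)$-structure with $d\omega=-4\sigma$.

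A $3$-dimensional submanifold $L\subset Z$ is \emph{Lagrangian} if $\omega|_L=0$. Then $\sigma|_L=0$ as well, so the tangent planes of $L$ are special Lagrangian. Let $\hat L\subset M$ be the preimage of $L$. Since $SU(3)$ is transitive on special Lagrangian planes, at each point of $\hat L$ we have
\begin{equation}
\label{eq:normal}
\begin{aligned}
\varphi_0&=e_{123}-\textstyle\sum e_i\wedge(\theta_0\wedge dy_i+dy_j\wedge dy_k),\\
\psi_0&=\theta_0\wedge dy_{123}-\textstyle\sum e_j\wedge e_k\wedge(\theta_0\wedge dy_i+dy_j\wedge dy_k).
\end{aligned}
\end{equation}
Here the sums are cyclic, $e_i$ is an orthonormal coframe of $L$, and $y_i$ are orthonormal coordinates on the normal space. This orients $L$ and its linking spheres, and identifies the normal bundle with $TL$.

If $Y$ is normal along $L$ and $\xi=\iota_Y\omega|_L$, then \eqref{eq:normal} gives $\iota_Y\sigma|_L=*\xi$. Hence
\begin{equation}
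\label{eq:jacobi}
(L_Y\omega)|_L=d\xi-4\,{*}\xi .
\end{equation}

\begin{definition}
\label{def:nondeg}
Let $G$ be a compact group of automorphisms of $\varphi_0$ which contains the circle in its centre and preserves $L$ and $c_1(\cP)$. The data are nondegenerate with respect to $G$ if:
\begin{enumerate}
\item[(N1)] every $G$-invariant solution of $\cL_0b=0$ has the form $L_Y\varphi_0$;
\item[(N2)] every $G$-invariant vector field preserving $\varphi_0$ lies in $\Lie(G)$;
\item[(N3)] there is no nonzero $G$-invariant $1$-form on $L$ with $*d\xi=4\xi$.
\end{enumerate}
\end{definition}

We have $Q_0\,{*}\cL_0=0$, so by (N1) the operator $\cA_0$ is injective on invariant forms. By (N3) and the Hodge decomposition, $*d-4$ is invertible on smooth invariant $1$-forms on $L$, and its inverse is bounded in every Sobolev norm.

\subsection{\texorpdfstring{Homotopy classes of $G_2$-structures}{Homotopy classes of G2-structures}}

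The homotopy classes of $G_2$-structures on a closed connected spin $7$-manifold form an affine space over $\Z$, with difference function $D$. A spin diffeomorphism $f$ acts by the translation $D(\varphi,f^*\varphi)=-24\widehat A(T_f)$, where $T_f$ is the mapping torus \cite[Lemma 1.1, Proposition 1.10]{CN15}. For $2$-connected manifolds the next lemma is contained in \cite{CN15}.

\begin{lemma}
\label{lem:finite}
A closed simply connected spin $7$-manifold $M$ with $p_1(M)\neq0$ in $H^4(M,\Q)$ has finitely many deformation classes of $G_2$-structures.
\end{lemma}
\begin{proof}
It suffices to find $f$ with $\widehat A(T_f)\neq0$. We use surgery on $M\times[0,1]$ relative to the boundary \cite{Wal99}. The normal invariants form the group $[\Sigma(M_+),G/O]$, which Pontryagin classes identify rationally with $H^3(M,\Q)\oplus H^7(M,\Q)$. The surgery obstruction is a homomorphism to $\Z$, and by the signature theorem it is nonzero on the second summand. So some normal invariant has zero obstruction and has a component $x\in H^3(M,\Q)$ with $x\,p_1(M)\neq0$.

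By the $h$-cobordism theorem it is realised by a diffeomorphism $f$ homotopic to the identity. Then $T_f\simeq M\times S^1$ and $p_1(T_f)=p_1(M)\pm x\times[S^1]$. Thus $T_f$ has signature zero and $p_1^2\neq0$, so $\widehat A(T_f)=p_1^2/896\neq0$.
\end{proof}

\section{Approximate solutions}
\label{sect3}

In this section and the next we assume the hypotheses of Theorem \ref{thm:glue}. We put $\eps=\ell/k$.

\subsection{The Taub--NUT space}

For $y\in\R^3$ let $r=|y|$ and $V=1+\eps/(2r)$. Let $\theta$ be the rotation-invariant connection with $d\theta=-*dV$ on the Hopf bundle over $\R^3\setminus0$, with period $2\pi\eps$ and generator $K$. Adding one point gives the Taub--NUT space $N_\eps\cong\C^2$. It has metric $V|dy|^2+V^{-1}\theta^2$ and hyperk\"ahler forms
\[
\omega_i=\theta\wedge dy_i+V\,dy_j\wedge dy_k .
\]
The product $\R^3\times N_\eps$ carries the torsion-free $G_2$-structure
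\begin{equation}
\label{eq:model}
\fm_\eps=e_{123}-\textstyle\sum e_i\wedge\omega_i,\qquad\Theta(\fm_\eps)=\vol_{N_\eps}-\sum e_j\wedge e_k\wedge\omega_i .
\end{equation}
The form $\varpi=d(\theta/V)$ is smooth, closed and anti-self-dual. Its length is comparable to $\eps/(r+\eps)^2$, and $e_i\wedge\varpi\in\Lambda^3_{27}$.

Take $\eps=1$ and $R=1+r$. Let $\cO^\beta$ be the space of forms $a$ on $\R^3\times N_1$ which are invariant under translations and under $K$, and satisfy $|\nabla^ja|\leqslant C_jR^{\beta-j}$ for all $j$. An inequality $\|a\|_\beta\lesssim\|a'\|_{\beta'}$ means that each seminorm of $a$ in $\cO^\beta$ is bounded by finitely many seminorms of $a'$ in $\cO^{\beta'}$. The following lemma is proved in Appendix \ref{appx}.

\begin{lemma}
\label{lem:TN}
In each statement below, the object obtained depends linearly and $SO(3)$-equivariantly on the given form.
\begin{enumerate}
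\item For a compactly supported $K$-invariant form $a$ on $N_1$ there is $c\in\R$ with $\|(a-c\varpi)/R\|\leqslant C\|(d+d^*)a\|$.
\item The radial homotopy operator $\cH$ of $\C^2$ maps $\cO^{\beta-1}$ continuously to $\cO^\beta$ for $\beta>0$. It satisfies $d\cH+\cH d=1$ on forms of positive degree along $N_1$.
\item For a $4$-form $E\in\cO^{1/3}$ supported in a region of bounded $r$, there is a $2$-form $\gamma\in\cO^{4/3}$ with
\begin{align*}
\|\gamma\|_{4/3}&\lesssim\|E\|_{1/3}+\|\pi_7dE\|_{-1/3},\\
\|d(E-4\,{*}Jd\gamma)\|_{-1/3}&\lesssim\|\pi_7dE\|_{-1/3}.
\end{align*}
\end{enumerate}
\end{lemma}

\subsection{\texorpdfstring{Geometry of the manifolds $M_k$}{Geometry of the manifolds Mk}}

Use the normal exponential map to identify a small tube $\{r<3r_0\}$ around $L$ with a disc bundle in $TL$. The Levi-Civita connection of $L$ gives a horizontal distribution on the tube, and from now on $dy_i$ denotes the covariant differential. We extend $r$ to a positive invariant function on $Z\setminus L$.

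Choose a connection on $\cP$ with $G$-invariant curvature $F$. By the Leray--Hirsch theorem we may assume that on the tube $F$ is pulled back from the unit normal bundle, where it is half the curvature of the vertical tangent bundle plus a closed form from $L$. So $F$ is half the area form of the linking spheres plus a bounded horizontal form. The circle bundle $(M/\Z_k)\otimes\cP$ then has a connection $\theta_\eps$ of period $2\pi\eps$ with
\[
d\theta_\eps=d\theta_0+\eps F .
\]

Over the tube, let $\theta_0'$ be the connection on $M$ pulled back from $\hat L$ by radial parallel transport. Then $\theta_0-\theta_0'$ is a smooth basic form vanishing along $L$. Put $\theta=\theta_\eps-(\theta_0-\theta_0')$. Its curvature $d\theta_0|_L+\eps F$ has no mixed components, and on each normal fibre $\theta$ is the Taub--NUT connection. Adding a copy of $L$ therefore completes the tube to a bundle of balls in $N_\eps$. This bundle has a $U(2)$-connection whose horizontal spaces are annihilated by $\theta$ and the $dy_i$. This defines the smooth manifold $M_k$ and a projection $\pi\colon M_k\to Z$.

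Let $G_k$ be the group of automorphisms of the circle bundle which preserve $\theta_\eps$ and cover elements of $G/S^1$. Since $Z\setminus L$ is simply connected, it is an extension of $G/S^1$ by the circle. It acts smoothly on $M_k$. \emph{All forms and vector fields in Sections \ref{sect3} and \ref{sect4} are invariant under $G$ or $G_k$.} Over $Z\setminus L$ we identify such objects on $M$ and on $M_k$ by replacing $\theta_0$ with $\theta_\eps$. Then
\begin{equation}
\label{eq:dd}
d=d_0+\eps F\wedge\iota_K,\qquad |F|\leqslant Cr^{-2}.
\end{equation}

Formula \eqref{eq:model} defines a $G_2$-structure $\fm_\eps$ on the tube in $M_k$. With $V=1$ and $\theta_0'$ in place of $\theta$, it defines $\fm_0$ on the tube in $M$. By \eqref{eq:normal}, $\varphi_0=\fm_0$ at the points of $\hat L$. On the tube,
\[
d=d_N+d_L+(\text{a bounded algebraic curvature term}),
\]
where $d_N$ is the fibrewise differential and $d_L$ comes from the horizontal covariant derivative $\nabla_L$. Equivariant linear operators on the fibres, such as those of Lemma \ref{lem:TN}, commute with $\nabla_L$.

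Put $w=r+\eps$. For a family of forms on $M_k$ we write $a=O(\eps^qw^\beta)$ if
\[
|(w\nabla_N)^i\nabla_L^ja|\leqslant C_{ij}\,\eps^qw^\beta\qquad\text{for all }i,j
\]
on the tube, in the metric of $\fm_\eps$, and all derivatives of $a$ are of size $\eps^q$ elsewhere. On $M\setminus\hat L$ we use the same notation with $r$ in place of $w$. The two notions agree on $\{r\geqslant\eps\}$, and there $\fm_\eps-\fm_0=O(\eps/r)$. Note that $d_N$ lowers $\beta$ by one, while $d-d_N$ does not lower it.

\subsection{The ansatz}

Let $\chi_0(r)$ equal $1$ for $r\leqslant r_0$ and $0$ for $r\geqslant2r_0$. Let $\chi_\eps=\chi(r/\eps)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Define a $G_2$-structure on $M_k$ by
\[
\varphi_\eps=\begin{cases}\fm_\eps+\chi_\eps(\varphi_0-\fm_0),&r\leqslant r_0,\\ \varphi_0+\chi_0(\fm_\eps-\fm_0),&r\geqslant2\eps .\end{cases}
\]

We also need to vary the model along $L$. A section $u=(P,p,\mu)$ of $\End(TL)\oplus T^*L\oplus\R$ defines an endomorphism of $TM_k$, and also of $TM$, by
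\[
U_u(X+Y)=\chi_0\cdot\bigl(PX+p(X)K+\mu Y\bigr)
\]
for $X$ horizontal and $Y$ tangent to the fibres over $L$. For small $u$ put
\[
\varphi_{\eps,u}=(1+U_u)^*\varphi_\eps,\qquad\varphi_{0,u}=(1+U_u)^*\varphi_0 .
\]
We write $U\cdot\varphi_0$ for the infinitesimal action of an endomorphism $U$.

\begin{lemma}
\label{lem:ansatz}
Let $u$ be small in $C^0$ and bounded in $C^\infty$. Then
\[
\cT(\varphi_{\eps,u})-\chi_\eps\cT(\varphi_{0,u})=O(\eps/w).
\]
The same bound holds for the derivative with respect to $u$ in any direction bounded in $C^\infty$.
\end{lemma}
\begin{proof}
This is clear for $r\geqslant r_0$, so let $r\leqslant r_0$. For a fibrewise $j$-form $a$,
\[
(1+U_u)^*a=(1+\mu)^ja+(1+\mu)^{j-1}p\wedge\iota_Ka .
\]
If $a$ is $d_N$-closed and $K$-invariant, so is $\iota_Ka$. Hence $\fm_{\eps,u}=(1+U_u)^*\fm_\eps$ and $\Theta(\fm_{\eps,u})=(1+U_u)^*\Theta(\fm_\eps)$ are $d_N$-closed. Their differentials therefore involve only $d-d_N$, and differ by $O(\eps/w)$ from $\chi_\eps$ times the corresponding differentials on $M$.

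Now write $\varphi_{\eps,u}=\fm_{\eps,u}+n_\eps$ and $\Theta(\varphi_{\eps,u})=\Theta(\fm_{\eps,u})+n'_\eps$, and similarly on $M$. Then $n_0$ and $n_0'$ are $O(r)$, while $n_\eps=\chi_\eps n_0$ and $n'_\eps=\chi_\eps n'_0+O(\eps)$. By \eqref{eq:dd}, both $dn_\eps-\chi_\eps d_0n_0$ and $dn'_\eps-\chi_\eps d_0n'_0$ are $O(\eps/w)$. All these relations can be differentiated in $u$.
\end{proof}

We call a family of $G_2$-structures on the manifolds $M_k$ \emph{admissible} if
\[
\varphi=\varphi_{\eps,u}+b,\qquad u=O(\eps^{2/3})\text{ in }C^\infty,\qquad b=O(\eps^{2/3}w^{1/3}).
\]
Such a family satisfies
\begin{equation}
\label{eq:close}
\varphi-\fm_\eps=O(w^{2/3})\ \text{ on the tube},\qquad\varphi-\varphi_0=O\bigl((\eps/r)^{2/3}\bigr)\ \text{ for }r\geqslant\eps .
\end{equation}

\subsection{Solving to arbitrary order}

For $0<\beta<1$, let $\cC^\beta$ be the space of forms on $M$ which stay in the H\"older space $C^\beta$ after any number of differentiations along vector fields tangent to $\hat L$. Subtracting a smooth extension of the values on $\hat L$ shows that
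\[
\cC^\beta=C^\infty+O(r^\beta).
\]
A pseudodifferential operator of order zero is continuous on $\cC^\beta$. Indeed, it is bounded on $C^\beta$, and its commutator with a vector field again has order zero.

An operator of order $-1$ maps $O(r^{\beta-1})$ continuously to $\cC^\beta$. To see this, write $f=O(r^{\beta-1})$ locally as
\[
f=\sum_i\partial_{y_i}\Bigl(y_i\int_0^1t^2f(x,ty)\,dt\Bigr),\qquad x\in\hat L,
\]
which is a sum of derivatives of terms $O(r^\beta)$.

\begin{prop}
\label{prop:formal}
For every $q$ there is an admissible family with $\cT(\varphi)=O(\eps^qw^{-2/3})$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:ansatz}, $\varphi_\eps$ works for $q=2/3$. Given such a family for some $q\geqslant2/3$, we improve $q$ to $q+1/3$. We call terms of size $O(\eps^{q+1/3}w^{-2/3})$ \emph{negligible}. Each correction will change $u$ by $O(\eps^q)$ and $b$ by $O(\eps^qw^{1/3})$, so the family stays admissible. We always write $E$ for the error of the current structure.

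\smallskip
\emph{Step 1: improving $E$ using $dE$.} Suppose that $E$ and $dE$ are both $O(\eps^qw^{\beta-1})$, where $\beta$ is $1/3$ or $2/3$. Then $d_NE$ is of the same size. Replace $\varphi$ by $\varphi-\chi_0\cH E$. A $4$-form has positive degree along the fibres. So by Lemma \ref{lem:TN}(2), rescaled, the new error on $\{r\leqslant r_0\}$ is
\[
E-d_N\cH E+O(\eps^qw^\beta)=\cH d_NE+O(\eps^qw^\beta)=O(\eps^qw^\beta).
\]
For $r\geqslant r_0$ the weight plays no role. Taking $\beta=1/3$, we obtain $E=O(\eps^qw^{1/3})$.

\smallskip
\emph{Step 2: the equation on the fibres.} By \eqref{eq:bianchi} and \eqref{eq:close}, we have $\pi_7d_NE=O(\eps^q)$, where $\pi_7$ refers to $\fm_\eps$. Apply Lemma \ref{lem:TN}(3) to $\chi_0E$ on each fibre, rescaled by $1/\eps$. The two norms on the right of that lemma are $O(\eps^{q+1/3})$ and $O(\eps^{q+2/3})$. Scaling back, we obtain
\[
\gamma=O(\eps^qw^{4/3}),\qquad d_N(\chi_0E-4\,{*}Jd_N\gamma)=O(\eps^qw^{-1/3}).
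\]
Add $d(\chi_0\gamma)$ to $\varphi$. This leaves $d\varphi$ unchanged. By \eqref{eq:close} the new error on the tube is $E-4\,{*}Jd_N\gamma+O(\eps^qw)$, so now $\cT(\varphi)=O(\eps^qw^{-1/3})$. Step 1 with $\beta=2/3$ then gives
\[
E=O(\eps^qw^{2/3}).
\]

\smallskip
\emph{Step 3: the equation on $M$.} Consider the operators $d$, $d{*}J$ and $\delta^*{*}$ acting on a form of size $O(\eps^qw^{2/3})$. Their commutators with $\chi_\eps$ give negligible terms. By \eqref{eq:dd} and \eqref{eq:close}, replacing them on $\{r\geqslant\eps\}$ by the operators of $\varphi_0$ costs $O(\eps^{q+2/3}r^{-1})$, which is also negligible.

Regard $\bar E=\chi_\eps E$ as a form on $M$. It is $O(\eps^q)$ in $\cC^{2/3}$. By the previous paragraph and \eqref{eq:bianchi}, $\delta_0^*{*}\bar E=O(\eps^{q+1/3}r^{-2/3})$. Therefore $\rho=*Q_0{*}\bar E$ is $O(\eps^{q+1/3})$ in $\cC^{1/3}$. By Lemma \ref{lem:fredholm}, the form $a=-\cA_0^{-1}{*}\bar E$ is $O(\eps^q)$ in $\cC^{2/3}$. Since $Q_0\,{*}\cL_0=0$, it satisfies
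\[
\cL_0a=-\bar E+\rho .
\]

Any smooth $4$-form along $\hat L$ is the value there of $\cL_0a_1$ for some smooth $a_1$. Indeed, $dy_{123}$ is basic and $\langle J\,dy_{123},dy_{123}\rangle=\frac14-\frac34\neq0$. So a functional multiple of $dy_{123}$ produces any prescribed $\theta_0\wedge e_{123}$ component. What remains has the form $\sum dy_i\wedge\gamma_i$, and is produced by $\sum y_i\gamma_i$. We use this to cancel the values of $\rho$ on $\hat L$. After adding a smooth form of size $O(\eps^{q+1/3})$ to $a$, we have
\begin{equation}
\label{eq:outer}
\cL_0a=-\bar E+O(\eps^{q+1/3}r^{1/3}).
\end{equation}

\smallskip
\emph{Step 4: matching along $L$.} Put $\dot\omega=(\iota_Ka)|_L$ and $\dot\sigma=(\iota_K{*}Ja)|_L$. These are smooth forms on $L$. The $\theta_0\wedge e_{123}$ component of $\cL_0a$ involves only derivatives tangent to $\hat L$, and $\bar E$ vanishes near $\hat L$. So \eqref{eq:outer} gives
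\[
d\dot\omega+4\dot\sigma=0 .
\]
Adding $L_Y\varphi_0$ to $a$ does not affect \eqref{eq:outer}. By \eqref{eq:jacobi} and (N3), we can choose a smooth $Y=O(\eps^q)$ so that $\dot\omega=0$. Then also $\dot\sigma=0$.

At a point of $\hat L$, the four conditions $\dot\omega=\dot\sigma=0$ are independent, as the form $dy_{123}$ shows. They define a $31$-dimensional space of $3$-forms. Let $\mathfrak p\subset\End(TM)$ be the stabiliser of the flag $\R K\subset T\hat L$. It has dimension $34$, and $\mathfrak p\cap\mathfrak g_2=\mathfrak{so}(3)$. The space $\mathfrak p\cdot\varphi_0$ satisfies the four conditions and has dimension $31$. Hence $a\in\mathfrak p\cdot\varphi_0$ along $\hat L$.

Every section of $\mathfrak p$ is the sum of some $U_v$ and an endomorphism vanishing on $T\hat L$. The latter is the derivative of a vector field vanishing on $\hat L$. After subtracting one more Lie derivative of $\varphi_0$, we therefore have
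\[
a=U_v\cdot\varphi_0+a',\qquad v=O(\eps^q)\text{ in }C^\infty,\qquad a'=O(\eps^qr^{2/3}).
\]

\smallskip
\emph{Step 5: the correction.} Replace $\varphi=\varphi_{\eps,u}+b$ by $\varphi'=\varphi_{\eps,u+v}+b+\chi_\eps a'$. Write $\cT'_0=(\cL_0,d_0\cL_0)$ for the derivative of $\cT$ at $\varphi_0$.

Changing $u$ to $u+v$ changes $\cT$ by $\chi_\eps\cT_0'(U_v\cdot\varphi_0)$, up to three errors. The presence of $b$ contributes $O(\eps^{q+2/3}w^{-2/3})$. Lemma \ref{lem:ansatz} contributes $O(\eps^{q+1}/w)$. Moving the base point of the derivative to $u=0$ contributes $O(\eps^{q+2/3})$. All three are negligible.

By the first paragraph of Step 3, adding $\chi_\eps a'$ changes $\cT$ by $\chi_\eps\cT_0'(a')$ up to negligible terms. So, modulo negligible terms, \eqref{eq:outer} gives
\[
\cT(\varphi')\equiv(E,dE)+\chi_\eps\cT_0'(a)\equiv(E,dE)-\chi_\eps(\bar E,d_0\bar E)\equiv0 .\qedhere
\]
\end{proof}

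\section{Exact solutions}
\label{sect4}

Fix an admissible family $\varphi$ from Proposition \ref{prop:formal} with $q\geqslant1$. Its torsion is uniformly bounded, and its curvature is $O(w^{-2})$. We divide the volume forms of $M_k$ and $M$ by the periods of $K$, so that they agree in the limit over $Z\setminus L$.

Hardy's inequality on $\R^3$ gives, for invariant tensors,
\begin{equation}
\label{eq:hardy}
\|a/w\|\leqslant C(\|\nabla a\|+\|a\|),
\end{equation}
because the Dirichlet integral of an invariant function on $N_\eps$ is the Euclidean one and $V/w^2\leqslant r^{-2}$. The same holds on $M$ with $r$ in place of $w$.

\subsection{Uniform linear estimates}

\begin{prop}
\label{prop:linear}
There is $C$ such that for all small $\eps$:
\begin{enumerate}
\item $\|Y\|+\|\nabla Y\|\leqslant C\|\delta Y\|$ for all invariant $Y$ orthogonal to $\Lie(G_k)$;
\item $\|b\|\leqslant C(\|\cL b\|+\|d\cL b\|+\|\delta^*b\|)$ for all invariant $3$-forms $b$.
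\end{enumerate}
\end{prop}
\begin{proof}
(1) Otherwise, by Lemma \ref{lem:energy}, there is a sequence with $\eps\to0$, $\|Y\|=1$, $\|\delta Y\|\to0$ and $\|\nabla Y\|$ bounded. By \eqref{eq:hardy} no mass concentrates at $L$. So a subsequence converges to an invariant field $Y_0\in H^1(M)$ with $\|Y_0\|=1$ and $L_{Y_0}\varphi_0=0$.

Each $X\in\Lie(G)$ gives a generator $X+\eps f_XK$ of $G_k$, where $df_X=-\iota_XF$. The function $f_X$ is radially constant on the tube, hence bounded. Thus $Y_0$ is orthogonal to $\Lie(G)$, which contradicts (N2).

(2) Suppose that $\eps\to0$, $\|b\|=1$, and the three norms on the right tend to zero. Since $d\cL b=-4d{*}Jb$, Lemma \ref{lem:energy} bounds $\|(d+d^*)b\|$. The Weitzenb\"ock formula for $wb$ then bounds $\|w\nabla b\|$.

\emph{The region near $L$.} By \eqref{eq:close}, the operators $d+d^*$ of $\varphi$ and of $\fm_\eps$, applied to $b$, differ by at most $Cw^{-1/3}(w|\nabla b|+|b|)$. The operator of $\fm_\eps$ is $D_N+D_L$ plus a bounded term, where $D_N=d_N+d_N^*$ and $D_L=d_L+d_L^*$ anticommute. Hence
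\[
\|D_N(\chi_0b)\|\leqslant C\eps^{-1/3}.
\]
Let $\hat\varpi$ be $\varpi$ scaled to have norm one on each fibre. Lemma \ref{lem:TN}(1) gives an invariant $1$-form $\xi$ on $L$ with $\|(\chi_0b-\xi\wedge\hat\varpi)/w\|\leqslant C\eps^{-1/3}$. So
\[
\|b-\xi\wedge\hat\varpi\|_{L^2(r\leqslant2\sqrt\eps)}\leqslant C\eps^{1/6}.
\]
The norm of $\hat\varpi$ on $\{r\geqslant\sqrt\eps\}$ tends to zero. It follows that $\|\xi\|$ is bounded, and that the norm of $b$ on $\{\sqrt\eps\leqslant r\leqslant2\sqrt\eps\}$ tends to zero.

\emph{The region away from $L$.} Regard $\bar b=\chi(r/\sqrt\eps)\,b$ as a form on $M$. By \eqref{eq:dd}, \eqref{eq:close} and the last statement,
\[
(d_0+d_0^*)\bar b=f_1+f_2,\qquad\|f_1\|\leqslant C,\qquad\|rf_2\|\to0 .
\]
By duality from Hardy's inequality, $f_2\to0$ in $H^{-1}(M)$. So $\bar b$ is the sum of a bounded sequence in $H^1$ and a null sequence in $L^2$. A subsequence converges in $L^2$ to some $b_0\in H^1(M)$. It satisfies $\cL_0b_0=0$ and $\delta_0^*b_0=0$ off $\hat L$, and hence everywhere. It is smooth by \eqref{eq:system}, and zero by (N1). We conclude that
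\begin{equation}
\label{eq:concentrate}
\|b-\chi_0\,\xi\wedge\hat\varpi\|\to0,\qquad\|\xi\|\to1 .
\end{equation}

\emph{The equation on $L$.} On the tube, the form $d(\theta/V)-d\theta_0|_L$ is smooth and closed, and it equals $\varpi+O(\eps/w)$. Divide it by the fibre norm of $\varpi$, which is a constant times $\sqrt\eps$, and call the result $\tilde\varpi$. Then $\tilde\varpi-\hat\varpi$ has fibre norm $O(\sqrt\eps)$ on the tube, and so has $d\chi_0\wedge\tilde\varpi$.

Let $\eta=(*d-4)^{-1}\xi$, so that $\eta$ and $d\eta$ are bounded in $L^2$. Put $\zeta=\chi_0\,\eta\wedge\tilde\varpi$. The fibre integral of $\hat\varpi\wedge\hat\varpi$ is $-1$, and $\xi\wedge\hat\varpi$ has type $27$ for $\fm_\eps$. So \eqref{eq:close} and \eqref{eq:concentrate} give
\[
\int\cL b\wedge\zeta=\int b\wedge d\zeta-4\langle Jb,\zeta\rangle=-\langle\xi,*d\eta-4\eta\rangle+o(1)=-1+o(1).
\]
The left side tends to zero, which is a contradiction.
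\end{proof}

\subsection{The nonlinear equation}

As in \cite{Zho26}, we solve a modified equation and remove the extra term with a compatibility identity.

\begin{proof}[Proof of Theorem \ref{thm:glue}]
After scaling lengths by $1/\eps$, the structures $\varphi$ have uniformly bounded geometry. So the constants in Sobolev and elliptic estimates grow at most like $\eps^{-\kappa}$. Below, $\kappa$ denotes exponents which may change from line to line but do not depend on $q$. We choose $q$ large compared with all of them.

By Proposition \ref{prop:linear}(1), the operator $\delta(\delta^*\delta)^{-1}\colon H^4\to H^5$ has norm at most $C\eps^{-\kappa}$. Since $\cL\delta Y=L_YE$, the operator $\delta^*{*}\cL$ has order one, with coefficients linear in $E$ and $\nabla E$. Hence
\[
\|Qb\|_{H^5}\leqslant C\eps^{-\kappa}\|b\|_{H^5},\qquad\|Q\,{*}\cL b\|_{H^5}\leqslant C\eps^{q-\kappa}\|b\|_{H^5}.
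\]
If $\cA b=f$, then $Qb=Qf-Q\,{*}\cL b$, $*\cL b=f-Qb$ and $\delta^*b=\delta^*Qb$. Proposition \ref{prop:linear}(2) and the elliptic estimate for \eqref{eq:system} now give
\[
\|b\|_{H^5}\leqslant C\eps^{-\kappa}\|f\|_{H^5}+C\eps^{q-\kappa}\|b\|_{H^5}.
\]
We absorb the last term. By Lemma \ref{lem:fredholm}, $\cA$ has an inverse on invariant forms, with norm at most $C\eps^{-\kappa}$ on $H^5$.

Consider the equation $*E(\varphi+b)+Qb=0$. It is equivalent to
\[
b=-\cA^{-1}{*}\Bigl(E(\varphi)-4\bigl(\Theta(\varphi+b)-\Theta(\varphi)-*Jb\bigr)\Bigr).
\]
The nonlinear term is a pointwise function of $b$ which vanishes to second order. The space $H^5$ is an algebra contained in $C^1$, and $\|E(\varphi)\|_{H^5}\leqslant C\eps^{q-\kappa}$. So for small $\eps$ the right side is a contraction of the ball of radius $\eps^{q/2}$ in $H^5$. Let $b$ be its fixed point. Then $\|b\|_{C^1}\to0$.

Write $Qb=\delta Y$ with $Y$ orthogonal to $\Lie(G_k)$. The Bianchi identity for $\varphi+b$ reads
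\[
0=\int E(\varphi+b)\wedge L_Y(\varphi+b)=-\|\delta Y\|^2-\langle\delta Y,L_Yb\rangle .
\]
By Proposition \ref{prop:linear}(1), $\|L_Yb\|\leqslant C\|b\|_{C^1}\|\delta Y\|$. Thus $\delta Y=0$ for small $\eps$, and $E(\varphi+b)=0$.

The form $b$ solves the first-order system $\cT(\varphi+b)=0$, $\delta^*b=0$, which has injective symbol. So $b$ is smooth. The limit of the volumes follows from \eqref{eq:close}, since $V$ is uniformly integrable on the tube.
\end{proof}

\section{\texorpdfstring{Lagrangian submanifolds of $\CP^3$}{Lagrangian submanifolds of CP3}}
\label{sect5}

\subsection{The round sphere}

On $\C^4$ let $\omega_I$ be the K\"ahler form and let $\Sigma=dz_1\wedge dz_2+dz_3\wedge dz_4$. The form $\frac12(\Sigma\wedge\bar\Sigma-\omega_I^2)$ is a Cayley form. Contracting it with the radial field $\partial$ gives a nearly-parallel structure $\varphi_0$ on the round $S^7$. It is invariant under $Sp(2)$ and under the Hopf action, whose quotient is $Z=\CP^3$. Contracting with $K$ gives
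\begin{equation}
\label{eq:omega}
\omega=i\,\alpha\wedge\bar\alpha-\omega_{FS},\qquad\alpha=\iota_\partial\Sigma=z_1dz_2-z_2dz_1+z_3dz_4-z_4dz_3,
\end{equation}
where $\omega_{FS}=\omega_I|_{S^7}$ is the Fubini--Study form.

\begin{lemma}
\label{lem:sphere}
Condition (N1) holds on $S^7$ for every $G$. The vector fields which preserve $\varphi_0$ and commute with $K$ form the algebra $\mathfrak{sp}(2)\oplus\R K$.
\end{lemma}
\begin{proof}
A solution of $\cL_0b=0$ is an infinitesimal deformation of the metric together with its Killing spinor; see \cite{AS12}. The variation of the metric solves the linearised Einstein equation, so on the round sphere it is a Lie derivative \cite[Chapter 12]{Bes87}. After removing it, we are left with a Killing spinor orthogonal to the given one. This variation is induced by $\mathfrak{so}(8)$, since $Spin(8)$ is transitive on unit Killing spinors.

A field preserving $\varphi_0$ and commuting with $K$ lies in $\mathfrak u(4)$ and preserves $\Sigma\wedge\bar\Sigma$. So it preserves $\Sigma$ up to phase.
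\end{proof}

\subsection{Two families of Lagrangian submanifolds}

Put $c=\cos\frac\pi8$ and $s=\sin\frac\pi8$, so that $8c^2s^2=1$. With $v$ ranging over the unit sphere of $\C^2$, define
\begin{align*}
A&=\{[x_1v_1:x_2v_2:x_1v_2:-x_2v_1]\ :\ |x_1|=c,\ |x_2|=s\}\cong S^2\times S^1,\\
B&=\{[v_1:v_2:1:0]\}\cong S^3 .
\end{align*}
Their analogues for the nearly K\"ahler structure of $\CP^3$ appear in \cite{Asl22,LV26}.

Let $\alpha_v=v_1dv_2-v_2dv_1$, so that $\omega_v=\frac i2\alpha_v\wedge\bar\alpha_v$ is the Fubini--Study form in $[v]$. On $A$ we have $\alpha=2x_1x_2\alpha_v$ and $\omega_{FS}=\omega_v$. On $B$ we have $\alpha=\frac12\alpha_v$ and $\omega_{FS}=\frac12\omega_v$. By \eqref{eq:omega}, both $A$ and $B$ are Lagrangian.

Write $z'=(z_1,z_2)$ and $z''=(z_3,z_4)$, and let $SU(2)\subset Sp(2)$ act on $z''$. Its diagonal circle preserves $A$ and $B$. So for $\eta=g[1:0]\in\CP^1$ with $g\in SU(2)$ we can define
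\[
A_\eta=gA,\qquad B_\eta=gB .
\]
All of these are invariant under the circle $T=\{\diag(e^{it},e^{-it},1,1)\}$. We measure angles on $\CP^1$ by identifying it with the unit sphere.

\begin{lemma}
\label{lem:disjoint}
The $A_\eta$ are pairwise disjoint, and the variations of $\eta$ give two pointwise independent normal fields on each of them. The $B_\eta$ are pairwise disjoint. Finally, $A_\eta$ and $B_{\eta'}$ are disjoint unless $\eta$ and $\eta'$ make the angle $\pi/4$.
\end{lemma}
\begin{proof}
Let $jz''=(-\bar z_4,\bar z_3)$. The map
\[
[z]\longmapsto[\,c^2\bar z_2\,z''+s^2z_1\,jz''\,]\in\CP^1
\]
is smooth and $SU(2)$-equivariant on the set where $z'\neq0$ and $z''\neq0$. It equals $[1:0]$ on $A$, and so equals $\eta$ on $A_\eta$. This proves the first statement. On $B_\eta$ we have $[z'']=\eta$ and $|z'|=|z''|$, which proves the second. On $A$, the equation $|z'|=|z''|$ means $|v_1|=|v_2|$, and then $|z_4/z_3|=\tan\frac\pi8$. This proves the third.
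\end{proof}

\subsection{Spectra of the curl operator}

\begin{lemma}
\label{lem:specA}
The $T$-invariant solutions of $*d\xi=4\xi$ on $A_\eta$ are exactly the variations of $\eta$. So they form a copy of $T_\eta\CP^1$.
\end{lemma}
\begin{proof}
The manifold $A$ is the Riemannian product of a sphere of radius $1/2$ and a circle of radius $cs=1/\sqrt8$. The eigenvalues of its Hodge Laplacian have the form $4l(l+1)+8m^2$. The value $16$ occurs only for $l=|m|=1$. On $1$-forms this eigenspace has dimension $18$, and its coexact part has dimension $12$. A reflection of the circle exchanges the eigenvalues $\pm4$ of $*d$. So the solutions of $*d\xi=4\xi$ form a space of dimension $6$.

Let $U(2)\subset Sp(2)$ be generated by the special unitary transformations of $v$ and the maps $(x_1,x_2)\mapsto(e^{it}x_1,e^{-it}x_2)$. It preserves $A$. By \eqref{eq:jacobi}, taking normal components maps $\mathfrak{sp}(2)/\mathfrak u(2)$ into the space of solutions. The source is irreducible of dimension $6$, and the map is nonzero since $Sp(2)$ is transitive on $Z$. So it is an isomorphism. The centraliser of $T$ in $\mathfrak{sp}(2)$ is $\Lie(T)\oplus\mathfrak{su}(2)$, and the claim follows.
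\end{proof}

\begin{lemma}
\label{lem:specB}
Every weight $m$ of the circle action $v\mapsto e^{it}v$ on the solutions of $*d\xi=4\xi$ on $B$ satisfies $1\leqslant|m|\leqslant2$.
\end{lemma}
\begin{proof}
The manifold $B$ is a Berger sphere with positive Ricci curvature. It fibres over a sphere of radius $1/\sqrt8$, with fibres of length $\pi$. The unit vertical form $e$ satisfies $de=\pm2\vol_{S^2}$, so $\nabla e$ has operator norm one.

A solution is coclosed, and Bochner's formula gives $\|\nabla\xi\|\leqslant4\|\xi\|$. If it has weight $m$, then
\[
2|m|\,\|\xi\|=\|L_{e^\sharp}\xi\|\leqslant\|\nabla\xi\|+\|\xi\|\leqslant5\|\xi\| .
\]
So $|m|\leqslant2$.

If $m=0$, write $\xi=fe+\xi'$ with $f$ and $\xi'$ basic. In terms of the Hodge star of the base, the equation becomes $4\xi'=-*df$ and $4f=\pm2f+*d\xi'$. Thus $\Delta f=8f$ or $\Delta f=24f$. The spectrum of the base is $\{8l(l+1)\}$, so $f=0$ and $\xi=0$.
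\end{proof}

\subsection{The configurations}

Let $\eta_+=[1:0]$ and $\eta_-=[0:1]$. For $n=1$, let $\Gamma_1\subset SU(2)$ be the diagonal circle and put
\[
L_1=A_{\eta_+}\sqcup A_{\eta_-}\sqcup B_{\eta_+}.
\]
For $n\geqslant3$, let $\eta_1=[1:1],\eta_2,\dots,\eta_{n-1}$ be equally spaced points on the equator. Let $\Gamma_n\subset SU(2)$ be their binary dihedral symmetry group of order $4(n-1)$, and put
\[
L_n=A_{\eta_+}\sqcup A_{\eta_-}\sqcup A_{\eta_1}\sqcup\dots\sqcup A_{\eta_{n-1}}\sqcup B_{\eta_+}\sqcup B_{\eta_-}.
\]
By Lemma \ref{lem:disjoint} these unions are disjoint. In all cases $L_n$ has $n+1$ components of type $A$.

\begin{prop}
\label{prop:config}
Theorem \ref{thm:glue} applies to $S^7$ and $L_n$, with the group $G$ generated by the Hopf circle, $T$ and $\Gamma_n$.
\end{prop}
\begin{proof}
Since $H^3(\CP^3)=0$, there are classes in $H^2(Z\setminus L_n,\Z)$ with degree one on all linking spheres. They form an affine space over $H^2(Z,\Z)=\Z$. The finite group $\pi_0(G)$ acts on it by translations, hence trivially. So any such class gives a suitable bundle $\cP$.

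Condition (N1) holds by Lemma \ref{lem:sphere}. By the same lemma, a field as in (N2) lies in $\R K\oplus\Lie(T)\oplus\mathfrak{su}(2)^{\Gamma_n}$, and this is $\Lie(G)$.

For each component $A_\eta$, the group $\Gamma_n$ contains a nontrivial rotation of $\CP^1$ about $\eta$. So (N3) holds there by Lemma \ref{lem:specA}. The diagonal subgroup of $\Gamma_n$ acts on $B_{\eta_\pm}$ through the circle of Lemma \ref{lem:specB}, either as the whole circle or as a cyclic group of order $2(n-1)\geqslant4$. So (N3) holds there as well.
\end{proof}

\section{\texorpdfstring{Pontryagin classes of the manifolds $M_k$}{Pontryagin classes of the manifolds Mk}}
\label{sect6}

Let $L=L_n$ and let $\pi\colon M_k\to Z=\CP^3$ be as above. The circle acts on $M_k$ with fixed set $L$, and freely elsewhere. The manifold $M_k$ is simply connected, because $Z\setminus L$ is simply connected and the fibre contracts in a $3$-sphere linking $L$. In this section cohomology has integer coefficients.

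\subsection{A four-dimensional cycle}

Let $S_0=\{[cv_1:sv_2:cv_2:-sv_1]\}\subset A$. This is a projective line. Let $g_t\in SU(2)$ be the real rotation of $z''$ through the angle $t$, and put $S_t=g_tS_0\subset A_{[\cos t:\sin t]}$. Define
\[
W=\bigcup_{0\leqslant t\leqslant t_1}S_t,\qquad t_1=\begin{cases}\pi/2,&n=1,\\ \pi/4,&n\geqslant3.\end{cases}
\]
By Lemma \ref{lem:disjoint}, $W$ is an embedded copy of $S^2\times[0,t_1]$. Its boundary spheres lie in two components of $L$, and $\partial_t$ is nowhere tangent to these components. The only other component which $W$ can meet is $B_{\eta_+}=B$.

The submanifold $B$ is cut out by $|z'|=|z''|$ and $z_4=0$. On $W$ these equations read
\[
|v_1/v_2|=1,\qquad c\sin t=s\cos t\cdot v_1/v_2 .
\]
They have the single solution $t=\pi/8$, $v_1=v_2$, and their differentials are independent there. So $W$ meets $B$ transversally in one point $x_0$.

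After a small isotopy, $W$ is a union of normal rays near its boundary and a normal disc near $x_0$. Then
\[
X=\pi^{-1}(W)
\]
is a closed oriented smooth $4$-dimensional submanifold of $M_k$. The circle acts on it with fixed set $X_0=S_0\sqcup S_{t_1}\sqcup\{x_0\}$.

\begin{prop}
\label{prop:p1}
For one of its orientations, $X$ has signature $1$ and
\[
\langle p_1(M_k),[X]\rangle=4 .
\]
\end{prop}
\begin{proof}
We use the localisation formula \cite{AB84}. Let $\lambda$ generate $H^2(BS^1)$. The normal bundle of $L$ in $M_k$ is a complex plane bundle on which the circle acts by scalars. Orient $X$ by the complex orientation at $x_0$. At this point the equivariant Euler class of $X$ is $\lambda^2$, and the equivariant classes $p_1(X)$ and $p_1(M_k)$ are both $2\lambda^2$.

Let $S$ be one of the two fixed spheres. Over $S$ the plane bundle splits as $\nu\oplus\nu'$, where the line bundle $\nu$ is tangent to $X$. The normal bundle of $L$ in $Z$ is then $\R\oplus\operatorname{Hom}(\nu,\nu')$, with $\R$ tangent to $W$. By Lemma \ref{lem:disjoint}, the second variation of $\eta$ gives a nowhere vanishing section of $\operatorname{Hom}(\nu,\nu')$. So $\nu'\cong\nu$.

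Orient $S$ compatibly with $X$ and $\nu$. Let $a_S$ be the degree of $\nu$, and let $e_S=\lambda+c_1(\nu)$ be its equivariant Euler class. On $S$, the equivariant classes $p_1(X)$ and $p_1(M_k)$ restrict to $e_S^2$ and $2e_S^2$. Localising the class $1$ gives
\[
0=\frac1{\lambda^2}+\sum_S\int_S\frac1{e_S}=\frac{1-\sum_S a_S}{\lambda^2},
\]
so $\sum_S a_S=1$. Localising the two Pontryagin classes gives
\[
\int_Xp_1(X)=2+\sum_Sa_S=3,\qquad\int_Xp_1(M_k)=2+2\sum_Sa_S=4 .\qedhere
\]
\end{proof}

\subsection{Cohomology}

\begin{prop}
\label{prop:cohomology}
We have $H^4(M_k)\cong\Z^n$. If $n=1$, then $H^4(M_k)\to H^4(X)$ is an isomorphism, and $M_k$ has the cohomology ring of $S^3\times(\CP^2\#\,2\overline{\CP}{}^2)$.
\end{prop}
\begin{proof}
We use the Smith--Gysin sequence of a semifree circle action \cite[Chapter III]{Bre72}:
\[
H^i(Z,L)\to H^i(M_k)\to H^{i-1}(Z,L)\oplus H^i(L)\to H^{i+1}(Z,L).
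\]
Let $h$ generate $H^2(Z)$. Each component of type $A$ contains a projective line, so
\[
H^2(Z,L)\cong H^1(L),\qquad H^3(Z,L)\cong H^2(L)/\Z h\cong\Z^n,\qquad H^5(Z,L)=0 .
\]
For small $t>0$, the class $\pi^*h^2$ is Poincar\'e dual to $\pi^{-1}(S_t)$, which bounds in $X$. So $\pi^*h^2=0$. The map $H^4(Z,L)\to H^4(M_k)$ factors through $H^4(Z)$ and therefore vanishes. This gives $H^4(M_k)\cong H^3(Z,L)\cong\Z^n$.

The maps $H^{i-1}(L)\to H^i(Z,L)$ are onto for $i=2,3$. So $H^3(M_k)$ embeds in a free group, and
\[
H^2(M_k)\cong\ker\bigl(H^1(Z,L)\oplus H^2(L)\to H^3(Z,L)\bigr).
\]
By Poincar\'e duality, $H^*(M_k)$ is torsion-free.

Now let $n=1$, and compare with the same sequence for $X$. We have $H^2(W,X_0)=0$. The restriction maps
\[
H^1(Z,L)\to H^1(W,X_0),\quad H^2(L)\to H^2(X_0),\quad H^3(Z,L)\to H^3(W,X_0)
\]
are isomorphisms of free groups of ranks $2$, $2$ and $1$. Hence $H^i(M_k)\to H^i(X)$ is an isomorphism for $i=2,4$, and $b_2=3$. By Proposition \ref{prop:p1} the intersection form of $X$ is indefinite, so up to sign it is that of $\CP^2\#\,2\overline{\CP}{}^2$. Since this form is unimodular, multiplication by the Poincar\'e dual of $X$ maps $H^{\mathrm{even}}(M_k)$ isomorphically onto $H^{\mathrm{odd}}(M_k)$. This determines the ring.
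\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:glue} and Proposition \ref{prop:config}, the manifold $M_k$ built from $L_n$ carries a nearly-parallel $G_2$-structure for all large $k$. It is simply connected. Propositions \ref{prop:p1} and \ref{prop:cohomology} give $H^4(M_k)\cong\Z^n$ and $p_1(M_k)\neq0$. By \cite[Proposition 2.2]{LeB25} it has no Sasaki--Einstein metric, so the structure is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homotopy}]
We use two results of Crowley and Nordstr\"om \cite[Theorems 1.9 and 1.14]{CN20} on closed simply connected $7$-manifolds. First, such a manifold is formal if $b_2\leqslant3$ and multiplication by some class in $H^3$ is a rational isomorphism $H^2\to H^5$. Second, the formal ones with a given integral cohomology ring and a given class $p_1$ fall into finitely many diffeomorphism types.

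Take $n=1$. By Propositions \ref{prop:p1} and \ref{prop:cohomology}, the manifolds $M_k$ have the stated cohomology ring and Pontryagin class, and both results apply. So infinitely many of them are diffeomorphic, as oriented manifolds, to a single $M$.

Part (1) is Lemma \ref{lem:finite}. It follows that infinitely many of our nearly-parallel structures lie in one deformation class on $M$. After pulling back by diffeomorphisms, they lie in one homotopy class. They are proper, as above, and by Theorem \ref{thm:glue} their volumes are asymptotic to $\Vol(S^7)/k$.
\end{proof}

\appendix

\section{Analysis on the Taub--NUT space}
\label{appx}

We prove Lemma \ref{lem:TN}. Here $\eps=1$, $D=d+d^*$, and all forms are $K$-invariant.

\subsection{The Hardy-type inequality}

Let $\mathcal V$ be the completion of the compactly supported forms on $N_1$ in the norm $\|\nabla a\|$. Hardy's inequality on $\R^3$, applied to $|a|$, gives $\|a/R\|\leqslant C\|\nabla a\|$. The curvature is $O(R^{-3})$. So by the Weitzenb\"ock formula, $\|Da\|^2$ differs from $\|\nabla a\|^2$ by a compact quadratic form on $\mathcal V$. Hence $\|\nabla a\|\leqslant C\|Da\|$ on the orthogonal complement of $\ker D$ in $\mathcal V$. For part (1) it remains to show that this kernel is $\R\varpi$.

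Since $N_1$ is hyperk\"ahler, the Weitzenb\"ock term vanishes except on anti-self-dual $2$-forms. So an element of the kernel is a closed anti-self-dual form. It can be written as $\theta\wedge a'-V{*}a'$ with $a'$ a $1$-form on $\R^3\setminus0$. Closedness says that $a'=df$ and that $Vf$ is harmonic. The function $f$ is bounded near $0$, so $Vf$ is a multiple of $1/r$ plus an entire harmonic function. The condition $a/R\in L^2$ forces the latter to be constant. Thus $f$ is an affine function of $1/V$, and $a$ is a multiple of $\varpi$.

\subsection{The homotopy operator}

Let $s_t$ be multiplication by $\sqrt t$ on $\C^2$. It sends $y$ to $ty$ and preserves $\theta$. The radial homotopy operator is
\[
\cH a=\int_0^1s_t^*(\iota_{r\partial_r}a)\,\frac{dt}t .
\]
Let $a\in\cO^{\beta-1}$ and $r\geqslant1$. In the coframe $e_i,\theta,dy_i$, pulling back by $s_t$ does not increase lengths. So the range $t\geqslant1/r$ contributes at most $C\int_0^1(tr)^\beta\,dt/t\leqslant Cr^\beta$. The range $t\leqslant1/r$ contributes a pull-back of the value of $\cH a$ at radius one, which is bounded. Derivatives are estimated in the same way. This proves part (2).

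\subsection{The linearised equation on the fibres}

In the same coframe, the Hodge Laplacian on invariant forms is asymptotic to the Laplacian of $\R^3$. So it is Fredholm on weighted H\"older spaces for non-integer weights $\beta$, and its cokernel consists of the harmonic forms of size $O(R^{-1-\beta})$; see \cite{LM85}. For $\beta>0$ such forms lie in $\mathcal V$ and are killed by $D$. They are therefore products of $\varpi$ with constant forms on $\R^3$.

The form $\varpi$ has degree two and decays exactly like $R^{-2}$. So $\Delta$ has continuous right inverses
\[
\mathcal G\colon\cO^{-2/3}(\Lambda^2)\to\cO^{4/3}(\Lambda^2),\qquad\mathcal G\colon\cO^{-4/3}(\Lambda^1)\to\cO^{2/3}(\Lambda^1).
\]
By averaging we make them equivariant. Since $\Delta$ commutes with $\pi_{14}$, we may assume that the first preserves $\Lambda^2_{14}$.

A harmonic $1$-form in $\cO^{2/3}$ is asymptotic to a constant combination of the harmonic forms $e_i$, $dy_i$ and $K^\flat=\theta/V$. By Bochner's formula and the maximum principle it equals that combination. Of these forms only $K^\flat$ is not closed. The form
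\[
\gamma_0=\tfrac13\textstyle\sum y_i\,(\omega_i+2e_j\wedge e_k)\in\cO^1(\Lambda^2_{14})
\]
is harmonic and $SO(3)$-invariant, and it satisfies $d^*\gamma_0=K^\flat$.

For $\gamma$ of type $14$ we have $\pi_1d\gamma=0$ and $\pi_7d\gamma=\frac14*(d^*\gamma\wedge\fm_1)$ \cite{Bry06}. Hence
\begin{equation}
\label{eq:type14}
*d{*}Jd\gamma=d^*d\gamma+\tfrac12*(dd^*\gamma\wedge\fm_1)=\Delta\gamma-\tfrac32\pi_{14}dd^*\gamma .
\end{equation}

Now let $E$ be as in part (3), and split $*dE=E_7+E_{14}$ into types. Since $*dE$ is coclosed, $d^*E_{14}=-d^*E_7$. Put
\[
\gamma_1=\tfrac14\mathcal GE_{14},\qquad a=-\tfrac14\mathcal Gd^*E_7 .
\]
Then $\|\gamma_1\|_{4/3}\lesssim\|E\|_{1/3}$ and $\|a\|_{2/3}\lesssim\|E_7\|_{-1/3}$. The $1$-form $d^*\gamma_1-a$ is harmonic and lies in $\cO^{2/3}$. So it equals $c_0K^\flat$ plus a closed form, with $|c_0|\lesssim\|E\|_{1/3}+\|E_7\|_{-1/3}$.

Take $\gamma=\gamma_1-c_0\gamma_0$. Then $4\Delta\gamma=E_{14}$ and $dd^*\gamma=da$. By \eqref{eq:type14},
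\[
*d(E-4\,{*}Jd\gamma)=E_7+6\pi_{14}da .
\]
Both estimates of part (3) follow. \qed

\end{document}
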